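\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Gap}{Gap}

\begin{document}
\title{The Price of Perfect Security}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bob wants to learn a function of his own $n$-bit input and Alice's. Either of them may cheat, but they share an ideal oblivious transfer. By Kilian's theorem, a number of transfers polynomial in the circuit size buys security with negligible error. We show that this theorem has no zero-error version: Deciding with perfect security whether $x-y \in \{1,2,4\}$ takes at least $2^n/3-2$ transfers, even of arbitrarily long strings, and even with unlimited communication and computation. The bound is tight up to a constant factor, and other functions need $\Theta(n2^n)$ string transfers. No finite collection of primitives escapes the exponential cost. The proof shows that a certain condition number is monotone under perfectly secure protocols. In contrast, we show that polynomially many bits of tailor-made correlated randomness suffice for every polynomial-size circuit.
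\end{abstract}

\section{Introduction}

Bob suspects that Alice is very slightly richer than he is. He would like to know whether her bank balance exceeds his by exactly one, two, or four dollars. Alice is willing to indulge him, provided that he learns nothing more, and Bob has no intention of disclosing his own balance. Luckily, there is a vending machine in the lobby. For a penny, it accepts two messages from one customer and shows the other customer whichever one he asks for. The first never finds out which was chosen, and the second never sees the remaining message.

Say the balances are $64$-bit numbers. If Alice and Bob trust each other to follow instructions, a few dollars' worth of pennies will settle the matter. If each expects the other to cheat, they can still manage at a modest price, as long as they put up with a tiny chance that the cheating works.

Suppose they put up with no such chance. We shall see that the job can still be done, but that it now costs more than $10^{18}$ pennies. No amount of conversation will lower the bill. The trouble is that the table of answers to Bob's question, regarded as a real matrix, is invertible but very nearly singular.

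\subsection{Preliminaries and Definitions}

A \textbf{box} is a trusted device that takes an input $x \in X$ from Alice and an input $y \in Y$ from Bob. It returns an output $w$ to Alice and an output $z$ to Bob, drawn from a joint distribution depending on $(x,y)$. All four range over finite sets, and separate calls use independent randomness. We regard a function $f : X \times Y \to Z$ as the box that gives $f(x,y)$ to Bob and nothing to Alice.\footnote{These are known as sender-receiver, or client-server, functionalities.} A \textbf{dealer} is a box with no inputs.

The vending machine is \textbf{oblivious transfer} (OT), the function $((s_0,s_1),c) \mapsto s_c$. It is a \textbf{bit OT} if the $s_i$ are bits and a \textbf{string OT} if they are strings of some common length. The parties may use it in either direction, and the length may change from call to call.

In a \textbf{protocol}, the parties toss private coins, exchange messages, call boxes, and finally produce outputs. The \textbf{transcript} lists the messages and the names of the boxes called, but not what went into or came out of the boxes. The transcript so far determines whether the next step is a message from Alice, a message from Bob, a call to a particular box, or the end. Messages are finite strings, coins may have any real bias, and computation is free. Honest runs must end with probability one; the number of rounds need not be bounded.

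A \textbf{simulator} for a cheating party is allowed a single call to the box being implemented, to which the honest party submits its true input. After seeing its own output from the box, the simulator may replace the honest party's output, if there is one, by an abort symbol. It then produces a view. A protocol for a box is \textbf{perfectly secure} if
\begin{itemize}
\item when both parties are honest, their outputs have the distribution prescribed by the box; and
\item every cheating strategy of either party has a simulator such that, for each input of the honest party, the cheater's view and the honest party's output have the same joint distribution in the protocol as in the simulation.
\end{itemize}
This is the usual stand-alone security with abort against malicious parties, with no efficiency demanded of the simulator. The protocol has \textbf{error} $\varepsilon$ if these distributions agree up to total variation distance $\varepsilon$.

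Logarithms are to base $2$. For a matrix $H$, we write $|H|$ for the matrix of absolute values of its entries and $\|H\|_1$ for their sum.

\subsection{Results}\label{results}

We ask, ``Can every function with a small circuit be computed with perfect security from a small number of oblivious transfers?'' The answer is no. Define the \textbf{gap function} on $\{0,\ldots,M-1\}^2$ by
\be
\Gap_M(x,y) = \begin{cases} 1 & \text{if } x-y \in \{1,2,4\}, \\ 0 & \text{otherwise.} \end{cases}
\ee
For $M=2^n$, it has circuits of size $O(n)$.

We prove (Theorem \ref{main}) that a perfectly secure protocol for $\Gap_M$ needs at least $M/2-3$ bit OTs, or $M/3-2$ string OTs, even in expectation. It needs $\Omega(M)$ calls if OT is replaced by any fixed finite list of boxes. The bound for string OT is tight up to a constant factor. In fact, we determine the number of string OTs needed by any full-dimensional function (Definition \ref{fulldim}), up to a constant factor and an additive $O(\log |X||Y|)$. It is the logarithm of a condition number, and for $n$-bit inputs the worst case is $\Theta(n2^n)$.

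The picture changes if the parties may commission a dealer to suit the function. Then $O(sn)$ bits suffice for any Boolean function with a circuit of size $s$ (Section \ref{application}). Finally, the lower bound survives a sufficiently small error. It follows that error $2^{-k}$ can cost $\Omega(k)$ string OTs on inputs only $\log k$ bits long (Appendix \ref{errorapp}).

\subsection{Kilian's completeness theorem}

Oblivious transfer owes its central place in cryptography to the following result \cite{kilian}.

\begin{thm}[J. Kilian]
A function with a circuit of size $s$ has a protocol with error $2^{-k}$ that uses a number of bit OTs polynomial in $s$ and $k$.
\end{thm}

\noindent Later protocols are much leaner \cite{ips, ikops}, but they too have an error. It is natural to hope that the error can be removed, because polynomial-size protocols with no error exist in two neighboring settings: for two parties who have OT and follow instructions \cite{gmw}, and for many parties of whom fewer than a third cheat \cite{bgw}.

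Two papers come closest. Ishai, Kushilevitz, Meldgaard, Orlandi, and Paskin-Cherniavsky \cite{ikmop} give a perfectly secure protocol for every function, using a dealer whose output has length exponential in the input length. (They also show that this can be impossible when both parties receive output.) Alon and Paskin-Cherniavsky \cite{ap} give a perfectly secure protocol from OT for every full-dimensional function. They observe that perfect reductions might lead to more efficient protocols, since no security parameter is involved. These works leave open whether the cost can be polynomial in the circuit size.

We know of no earlier superpolynomial lower bound on the number of OTs used by unrestricted protocols for a function with small circuits. The entropy methods of \cite{dm, ww} apply already to parties who follow instructions, so they cannot exceed the circuit size by more than a constant factor. The same is true of the linear-algebraic approach of \cite{npp}. Hiwatashi and Nuida \cite{hn} prove an exponential lower bound on correlated randomness, but for protocols whose communication is required to be optimal.

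Our argument has two relatives. Prabhakaran and Rosulek \cite{pr} call a box splittable if, roughly, two copies of it joined by a translator behave like a single copy. Our condition number measures the cost of such a splitting when the translator may use negative probabilities. Kopp and Wiltshire-Gordon \cite{kw} express security against each of two parties as a linear identity, and apply both identities to one expression, to prove that a coin hidden from both has rational bias. We use that device in equation \eqref{key}.

\section{Counting oblivious transfers}

For comparison, we recall what happens when nobody cheats \cite{gmw}.

\begin{prop}
If $f$ has a circuit made of XOR gates, NOT gates, and $s$ AND gates, then parties who follow instructions may compute it with perfect privacy using $2s$ bit OTs.
\end{prop}
\begin{proof}
The value on each wire is kept as a sum modulo $2$ of a bit held by Alice and a bit held by Bob. Only AND gates need interaction, and each has two cross terms $ab$, with $a$ known to Alice and $b$ to Bob. Alice picks a random bit $r$ and offers $(r, r+a)$; Bob chooses $b$ and receives $r+ab$. At the end, Alice sends her bits for the output wires. She has received nothing, and Bob has received uniform bits followed by a message determined by them, by $y$, and by $f(x,y)$.
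\end{proof}

\noindent So $O(n)$ transfers compute $\Gap_{2^n}$ privately. Any larger lower bound has to make real use of the cheaters.

\subsection{Condition numbers}

We identify a box with the matrix
\be
F\big((x,w),(y,z)\big) = \Pr[\text{outputs are } w,z \mid \text{inputs are } x,y].
\ee
Rows record what Alice sees, and columns record what Bob sees. We always delete the rows and columns that are identically zero. The matrix of a function $f$ thus has a row for each $x$ and a column for each $(y,z)$ with $z$ in $Z_y := f(X,y)$. The entry is $1$ if $f(x,y)=z$ and $0$ otherwise.

For a nonnegative matrix $Q$ indexed like $F$, put
\be
\mass(Q) := \max_{x,y} \sum_{w,z} Q\big((x,w),(y,z)\big).
\ee
A matrix of mass at most one describes a box that sometimes jams, stopping the protocol for good.

A \emph{generalized inverse} of $F$ is a real matrix $H$ with $FHF=F$. To get one, invert a nonsingular square submatrix of maximal size and pad the result with zeros.

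\begin{defn}
The \textbf{condition number} of a box $F$ is
\be
\kappa(F) := \min \big\{ \mass(F\,|H|\,F) \;:\; FHF = F \big\}.
\ee
\end{defn}

\noindent Since $F$ has no zero row or column, $H \mapsto \mass(F|H|F)$ is a norm, and the minimum is attained. We have $\kappa(F) \geq 1$ because $F|H|F \geq F$ entrywise. Exchanging the roles of Alice and Bob transposes $F$ and leaves $\kappa$ alone. For a function, the definition simplifies to a variant of the Bauer--Skeel condition number of numerical analysis:
\be\label{rowsum}
\mass(F|H|F) = \max_x \sum_{y} \sum_{x'} \big|H\big((y,f(x,y)),x'\big)\big|,
\ee
the largest row sum of $F|H|$. Every entry of $H$ occurs in one of these sums. So an optimal $H$ has entries of absolute value at most $\kappa(f)$, and $\|H\|_1 \leq |X|\,\kappa(f)$.

Oblivious transfer is well conditioned, however long its strings are.

\begin{lem}\label{ot}
String OT has a generalized inverse each of whose rows has $\ell_1$-norm at most $3/2$. Its condition number is at most $3$, and that of bit OT is at most $2$.
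\end{lem}
\begin{proof}
Let $\mu$ be the uniform distribution on pairs $(s_0,s_1)$, and let $\mu_{c,s}$ be $\mu$ conditioned on $s_c=s$. Take row $(c,s)$ of $H$ to be $\mu_{c,s} - \frac12\mu$. Then row $(s_0,s_1)$ of $FH$ is the signed measure
\be
\mu_{0,s_0} + \mu_{1,s_1} - \mu .
\ee
Multiplying by $F$ computes its two marginals, which are the point masses at $s_0$ and at $s_1$. Hence $FHF=F$. Each row of $H$ has norm at most $3/2$. For bits, its entries are $\frac38, \frac38, -\frac18, -\frac18$, so it has norm $1$. Now use \eqref{rowsum}.
\end{proof}

\subsection{Protocols as matrix products}\label{products}

Fix a protocol for a box $F$. Let $\tau$ be a complete transcript, in which the boxes $F_1, \ldots, F_N$ are called, and let $H_i$ attain $\kappa(F_i)$. Put
\be
P_\tau := F_1 \otimes \cdots \otimes F_N, \qquad G_\tau := H_1 \otimes \cdots \otimes H_N, \qquad K_\tau := \prod_{i} \kappa(F_i).
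\ee
Then $P_\tau G_\tau P_\tau = P_\tau$. A row index $a$ of $P_\tau$ lists Alice's input and output at every call; we call it her \emph{record}. A column index $b$ is a record for Bob.

Run Alice's program by itself on input $x$, feeding it Bob's messages from $\tau$ and the box outputs from $a$. Let $A_\tau((x,w),a)$ be the probability that it produces her messages in $\tau$, the box inputs in $a$, and the final output $w$. Define $B_\tau(b,(y,z))$ in the same way for Bob. Here $(x,w)$ and $(y,z)$ range over the rows and columns of $F$.

The probability of an entire run is a product of conditional probabilities, one for each step. Collect Alice's factors, the boxes' factors, and Bob's factors, and sum over the records. This gives
\be\label{run}
\Pr[\tau, w, z \mid x,y] = (A_\tau P_\tau B_\tau)\big((x,w),(y,z)\big).
\ee
In particular, the first requirement of perfect security implies that
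\be\label{correct}
\sum_\tau A_\tau P_\tau B_\tau = F.
\ee
There may be infinitely many transcripts, so we need a way to control sums over all of them.

\begin{lem}[Tampering lemma]\label{tamper}
In any protocol, $\sum_\tau K_\tau^{-1} A_\tau P_\tau |G_\tau| P_\tau B_\tau$ has mass at most one.
\end{lem}
\begin{proof}
Without telling the parties, replace each box $F_i$ by $F_i|H_i|F_i/\kappa(F_i)$, which is a box that may jam. The matrices $A_\tau$ and $B_\tau$ depend only on the programs and do not change. The matrix $P_\tau$ becomes $K_\tau^{-1}P_\tau|G_\tau|P_\tau$. By the computation that gave \eqref{run}, the terms to be added for a fixed $(x,y)$ are the probabilities of disjoint events in this experiment.
\end{proof}

The second requirement of perfect security also turns into linear algebra.

\begin{lem}[Script lemma]\label{script}
If the protocol is perfectly secure, then for each $\tau$ there are nonnegative matrices $U_\tau$ and $V_\tau$ with
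\be
A_\tau P_\tau = F U_\tau \qquad \text{and} \qquad P_\tau B_\tau = V_\tau F.
\ee
\end{lem}
\begin{proof}
Fix $\tau$ and a record $b$. Consider a cheating Bob who treats $(\tau,b)$ as a script: He sends the messages and box inputs written there, and he quits as soon as he receives something that disagrees with it. If Alice has input $x$, the probability that he finishes the script and she outputs $w$ is $(A_\tau P_\tau)((x,w),b)$.

This Bob has a simulator. Let $U_\tau((y,z),b)$ be the probability that it submits $y$, times the probability that, having submitted $y$ and received $z$, it leaves Alice's output alone and produces a view in which the script is finished. In the simulation, the event above has probability
\be
\sum_{y,z} F\big((x,w),(y,z)\big)\, U_\tau\big((y,z),b\big).
\ee
This proves the first identity, one column at a time. A scripted Alice gives the second.
\end{proof}

\begin{rmk}
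Scripted cheaters never adapt to what they receive, except by quitting. The lemma therefore also holds in models with simultaneous messages or parallel calls, whether or not a cheater may wait to hear the other side first.
\end{rmk}

\subsection{Few transfers: what can't be done}

We first show that well-conditioned boxes can only build well-conditioned boxes. Then we exhibit simple functions that are very badly conditioned.

\subsubsection{Monotonicity}

\begin{thm}\label{monotone}
If a box $F$ has a perfectly secure protocol in which $K_\tau \leq K$ on every honest run, then $\kappa(F) \leq K$.
\end{thm}
\begin{proof}
Set $H_\tau := U_\tau G_\tau V_\tau$. Using one identity of the script lemma on the left and the other on the right,
\be\label{key}
F H_\tau F = A_\tau P_\tau G_\tau P_\tau B_\tau = A_\tau P_\tau B_\tau .
\ee
Because $U_\tau$ and $V_\tau$ are nonnegative, we also have, entrywise,
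\be
F|H_\tau|F \leq F U_\tau |G_\tau| V_\tau F = A_\tau P_\tau |G_\tau| P_\tau B_\tau .
\ee
The tampering lemma now gives
\be\label{total}
\mass\Big( \sum_\tau K_\tau^{-1} F|H_\tau|F \Big) \leq 1.
\ee
Let $H$ be the sum of the $H_\tau$ over all $\tau$ with $K_\tau \leq K$. By \eqref{total}, the sum converges absolutely and $\mass(F|H|F) \leq K$. The omitted transcripts contribute nothing to \eqref{correct}, so $FHF=F$ by \eqref{key}.
\end{proof}

A protocol might be cheap most of the time and expensive once in a long while. For functions, this doesn't help.

\begin{prop}\label{expected}
In any perfectly secure protocol for a function $f$, there are inputs on which the honest transcript satisfies $\E[\log K_\tau] \geq \log \kappa(f)$.
\end{prop}
\begin{proof}
Let $H' := \sum_\tau K_\tau^{-1} H_\tau$, and let $c(x,y) := \E[K_\tau^{-1} \mid x,y] > 0$. Honest Bob always outputs $f(x,y)$, so \eqref{run} and \eqref{key} give
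\be
(FH'F)\big(x,(y,z)\big) = c(x,y)\, F\big(x,(y,z)\big).
\ee
Summing over $z$ shows that $c(x,y)$ is the sum of row $x$ of $FH'$. It is therefore a number $c(x)$ independent of $y$, and $FH'F = DF$, where $D$ is diagonal with entries $c(x)$.

This equation shows that $D$ maps the column space of $F$ into itself. Being invertible, it maps that space onto itself, so $D^{-1}F = FR$ for some $R$. Now
\be
F(H'D^{-1})F = FH'FR = DFR = F.
\ee
By \eqref{total}, the row sums of $F|H'|$ are at most one. Hence $\kappa(f) \leq 1/c(x)$ for the $x$ minimizing $c(x)$. Jensen's inequality gives $\log(1/c(x)) \leq \E[\log K_\tau \mid x,y]$.
\end{proof}

\subsubsection{Functions from ill-conditioned matrices}

Let $T$ be an invertible $\{0,1\}$-matrix with rows $x = 1, \ldots, M-1$ and columns $y=0,\ldots,M-2$. Border it with a zero row $x=0$ and a zero column $y=M-1$. The result is the table of a Boolean function $f_T$ on $\{0,\ldots,M-1\}^2$. Write $\chi(T)$ for the largest absolute value of an entry of $T^{-1}$.

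\begin{prop}\label{border}
The matrix $F$ of $f_T$ has rank $M$, and
\be
\chi(T)/2 \;\leq\; \kappa(f_T) \;\leq\; 2M^2\chi(T)+1.
\ee
\end{prop}
\begin{proof}
For $y \leq M-2$, let $\lambda_y$ be row $y$ of $T^{-1}$, extended by a coordinate $x=0$ that makes its entries sum to zero. For $x \geq 1$, let $\xi_x$ be the column vector with $T^{-1}(y,x)$ in position $(y,1)$, for each $y \leq M-2$, and zeros elsewhere. Writing $e$ for standard basis vectors,
\be\label{test}
\lambda_y F = e_{(y,1)} - e_{(y,0)}, \qquad F\xi_x = e_x, \qquad \lambda_y F \xi_x = T^{-1}(y,x).
\ee
So any generalized inverse $H$ satisfies
\be
T^{-1}(y,x) = (\lambda_y F) H (F \xi_x) = H\big((y,1),x\big) - H\big((y,0),x\big),
\ee
which gives the lower bound.

For the upper bound, let $H$ have $\lambda_y$ in row $(y,1)$, the vector $e_0$ in row $(M-1,0)$, and zeros elsewhere. Then $FH$ is the $M \times M$ identity, and \eqref{rowsum} is at most $2M^2\chi(T)+1$.
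\end{proof}

Triangular Toeplitz matrices are a familiar source of large inverses; see Graham and Sloane \cite{gs}. The gap function comes from one of them. Let $\rho = 1.4655\ldots$ be the real root of $\rho^3=\rho^2+1$, and note that $2 < \rho^2 < 3 < \rho^3$.

\begin{cor}\label{gap}
For $M \geq 6$, we have $\rho^{M-6} \leq \kappa(\Gap_M) \leq 2M^2\rho^{M}+1$.
\end{cor}
\begin{proof}
Here $\Gap_M = f_T$, where $T(x,y)=1$ exactly when $x-y \in \{1,2,4\}$. Define $u_i = 0$ for $i<0$, $u_0=1$, and $u_i = -u_{i-1}-u_{i-3}$ for $i>0$. Then $T^{-1}(y,x) = u_{y-x+1}$, because
\be
\sum_y T(x',y)\, u_{y-x+1} = u_{x'-x} + u_{x'-x-1} + u_{x'-x-3}
\ee
is $1$ if $x'=x$ and $0$ otherwise. The sequence begins $1,-1,1,-2,3,-4,6$. Its signs alternate, so $|u_i| = |u_{i-1}|+|u_{i-3}|$ for $i>0$. By induction, $\rho^{i-2} \leq |u_i| \leq \rho^i$ for $i \geq 0$. Thus $\chi(T) = |u_{M-2}|$ lies between $\rho^{M-4}$ and $\rho^M$. Apply Proposition \ref{border}.
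\end{proof}

\subsection{Many transfers: what can be done}

We now show that, for a large class of functions, the condition number is essentially the only obstacle. The class was introduced for Boolean functions by Asharov \cite{asharov}, and it is the one treated in \cite{ap}.

\begin{defn}\label{fulldim}
A function is \textbf{full-dimensional} if the rows of its matrix span the space of all vectors $v$ for which $\sum_{z \in Z_y} v(y,z)$ does not depend on $y$.
\end{defn}

\noindent For $f_T$ this space has dimension $M$, so $f_T$ is full-dimensional by Proposition \ref{border}.

\begin{thm}\label{upper}
A full-dimensional function $f$ has a perfectly secure protocol using $O(\log \kappa(f) + \log (2|X||Y|))$ string OTs.
\end{thm}

\noindent The plan follows Alon and Paskin-Cherniavsky \cite{ap}. When Bob catches Alice cheating, he substitutes a random input for hers. This moves his output distribution into the interior of the polytope of legitimate distributions, where a small error does no harm. Our task is to make the error small enough with very few calls. We make no attempt to keep the strings short.

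\subsubsection{The protocol}

Bob will encode his input so that a few bits of the encoding say nothing about it, as in Lindell and Pinkas \cite{lp}. The following standard lemma is proved in Appendix \ref{codeapp}.

\begin{lem}[Encoding lemma]\label{encoding}
Let $\ell, d \geq 1$ be integers with $|Y| \leq 2^\ell$, and let $m = 8(\ell+d)$. There is a surjection $\eta : \{0,1\}^m \to Y$ such that, for every $y$, any $d$ coordinates of a uniform element of $\eta^{-1}(y)$ are jointly uniform.
\end{lem}

Take the least such $\ell$ and the least $d$ with $2^d \geq 8|X|^2\kappa(f)$. Set $k := 2m+d$. Identify $X$ with $\Z/|X|\Z$, and write elements of $Z$ as bit strings of a fixed length. A \emph{deck} consists of a permutation $\pi$ of $X$ and strings $R(i,c)$, for $1 \leq i \leq m$ and $c \in \{0,1\}^m$, satisfying
\be\label{deck}
R(1,c) \oplus \cdots \oplus R(m,c) = \big( f(\pi(p), \eta(c)) \big)_{p \in X} \quad \text{for all } c.
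\ee

For each $j \in \{0,1\}^k$, Alice independently draws a uniformly random deck $(\pi_j, R_j)$. She splits the \emph{pointer} $p_j := \pi_j^{-1}(x)$ into $k$ random additive shares. The parties then make $m+k$ calls to string OT, with Alice sending. As in \cite{np}, Bob spells out his selections one bit at a time.
\begin{itemize}
\item In call $i \leq m$, string number $\beta \in \{0,1\}$ lists the $R_j(i,c)$ for all $j$ and all $c$ with $c_i=\beta$.
\item In call $m+i$, string number $\beta$ lists the entire deck $j$ for each $j$ with $j_i \neq \beta$, and the $i^{\rm th}$ share of $p_j$ for each $j$ with $j_i = \beta$.
\end{itemize}
Bob picks $c \in \eta^{-1}(y)$ and $j \in \{0,1\}^k$, independently and uniformly. He uses the bits of $c$ in the first $m$ calls and the bits of $j$ in the rest. In this way he obtains the pointer $p_j$ and at least one copy of every deck other than deck $j$.

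He \emph{accepts} if each of these copies really is a deck and agrees with the strings he received in the first $m$ calls. In that case he outputs entry $p_j$ of $\bigoplus_i R_j(i,c)$, or a fixed element of $Z_y$ if that entry is not in $Z_y$. (He reads pointer shares modulo $|X|$, so $p_j$ is always defined.) If he rejects, he outputs $f(x',y)$ for a uniformly random $x' \in X$.

Honest parties plainly get the right answer. The number of calls is $24\ell+25d$, as promised.

\subsubsection{When Bob cheats}

Fix Bob's choices $(c,j)$, and put $y=\eta(c)$. We claim that the distribution of the strings he receives depends on $x$ only through $f(x,y)$.

For $j' \neq j$, he misses a share of $p_{j'}$, so everything he sees with index $j'$ is independent of $x$. For $c' \neq c$, he misses one of the strings $R_j(i,c')$, so those he sees are uniform and independent of the rest. What remains is a random sharing of the list $(f(\pi_j(p),y))_p$ and a random sharing of $p_j$. The list is independent of $x$. Given the list, $p_j$ is uniform among the positions holding the value $f(x,y)$. This proves the claim.

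Alice's first $m$ calls don't involve $x$, so the simulator can play them honestly. It learns $c$, submits $y=\eta(c)$, and receives $z$. It then finishes Alice's program using any $x^*$ with $f(x^*,y)=z$. Even if Bob chooses adaptively, the probability of a view is the probability that he makes its choices when shown its strings, times the probability that those choices select those strings. By the claim, this is the same for $x^*$ as for $x$.

\subsubsection{When Alice cheats}

Alice receives nothing, so we may fix all the strings she offers. Let $v(y,z)$ be the probability that Bob outputs $z$ on input $y$. It suffices to write $v=\nu F$ for a probability vector $\nu$ on $X$; the simulator then submits a sample from $\nu$.

Let $C_j$ be the set of $c \in \{0,1\}^m$ such that Bob accepts with choices $(c,j)$. With $j$ fixed, his test of the string from call $i \leq m$ depends only on $c_i$. So $C_j$ is empty or a subcube. Let $\phi_j := 1-|C_j|/2^m$, and let $\phi$ be the average of the $\phi_j$.

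Call $j$ \emph{sound} if there is a single permutation $\pi$ such that the strings $R_j(i,c)$ offered in the first $m$ calls satisfy the equation in \eqref{deck} for every $c \in C_j$. In that case put $x_j := \pi(p_j)$; whenever Bob chooses $j$ and accepts, he outputs $f(x_j,y)$. If $j$ is unsound, pick $x_j$ arbitrarily.

\begin{lem}\label{sound}
The fraction of unsound indices is at most $2^{2-d}\phi$.
\end{lem}
\begin{proof}
If $C_j$ is empty, then $j$ is sound. If $\emptyset \neq C_j \subseteq C_{j'}$ for some $j' \neq j$, then $j$ is again sound, since the copy of deck $j$ delivered by the choice $j'$ passes inspection at every $c \in C_j$. Unsound indices therefore have distinct subcubes, and their fraction is at most $3^m/2^k \leq 2^{-d}$. Moreover, if some $j$ is unsound, then no other $C_{j'}$ is the whole cube. So $\phi_{j'} \geq 1/2$ for all $j' \neq j$, and $\phi \geq 1/4$.
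\end{proof}

Let $\mu$ be the uniform distribution on $X$, let $\nu_j := (1-\phi_j)e_{x_j} + \phi_j \mu$, and let $\bar\nu$ be the average of the $\nu_j$. Every coordinate of $\bar\nu$ is at least $\phi/|X|$. We compare $v$ with $\bar\nu F$.

Condition on a sound $j$. If $C_j$ is empty or fixes at most $d$ coordinates, the encoding lemma says that Bob rejects with probability exactly $\phi_j$, whatever his input. His output probabilities are then exactly $\nu_j F$. If $C_j$ fixes more than $d$ coordinates, then $1-\phi_j$ and his acceptance probability both lie in $[0,2^{-d}]$. His output probabilities then differ from $\nu_j F$ by at most $2^{-d} \leq 2^{1-d}\phi_j$ in each coordinate. For an unsound $j$, they differ by at most $1$. Averaging over $j$ and using Lemma \ref{sound}, we find that every coordinate of
\be
\delta := v - \bar\nu F
\ee
has absolute value at most $2^{3-d}\phi$.

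We have $\sum_z \delta(y,z)=0$ for all $y$. Since $f$ is full-dimensional, $\delta$ lies in the row space of $F$, so $\delta = \delta H F$ for an optimal generalized inverse $H$. Each coordinate of $\delta H$ has absolute value at most
\be
2^{3-d}\phi\, \|H\|_1 \leq 2^{3-d}\phi\, |X|\, \kappa(f) \leq \phi/|X|.
\ee
Hence $\nu := \bar\nu + \delta H$ is nonnegative, and $\nu F = v$. Summing over $z$ for any one $y$ shows that the coordinates of $\nu$ add up to one. This proves Theorem \ref{upper}. \qed

\subsection{The final count}

The worst functions come from the following theorem of \cite{av}.

\begin{thm}[N. Alon and V. H. V\~u]\label{alonvu}
The maximum of $\chi(T)$ over invertible $r \times r$ matrices with entries in $\{0,1\}$ is $r^{(1/2+o(1))r}$.
\end{thm}

We can now assemble the bounds announced in Section \ref{results}.

\begin{thm}\label{main}
Let $M=2^n$, with $n \geq 3$.
\begin{enumerate}
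\item Every perfectly secure protocol for $\Gap_M$ has inputs on which the expected number of calls is at least $M/2-3$ if it uses bit OT, at least $M/3-2$ if it uses string OT, and $\Omega(M)$ if it uses any fixed finite list of boxes. Conversely, $O(M)$ string OTs suffice.
\item Every full-dimensional function of two $n$-bit inputs has a perfectly secure protocol using $O(n2^n)$ string OTs, and some Boolean ones need $\Omega(n2^n)$.
\end{enumerate}
\end{thm}
\begin{proof}
If every available box has condition number at most $C$, then a transcript with $N$ calls has $\log K_\tau \leq N \log C$. By Proposition \ref{expected} and Corollary \ref{gap}, there are inputs on which $\E[N \log C] \geq (M-6)\log\rho$. Lemma \ref{ot} lets us take $C=2<\rho^2$ for bit OT and $C=3<\rho^3$ for string OT. The converse is Theorem \ref{upper} together with the upper bound in Corollary \ref{gap}.

For the second part, the matrix of any function with $|X|=M$ has rank at most $M$. By Cramer's rule, the inverse of a nonsingular submatrix of maximal size has entries of absolute value at most $M!$. So $\kappa(f) \leq M^2 M!$, and Theorem \ref{upper} gives $O(M\log M)$. On the other hand, Theorem \ref{alonvu} and Proposition \ref{border} give a function with $\log\kappa(f_T) \geq (1/2-o(1))M\log M$, and Proposition \ref{expected} applies to it.
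\end{proof}

\section{Application to Correlated Randomness}\label{application}

Suppose Alice and Bob give up on the vending machine and hire a dealer. The dealer knows which function they want, hands each of them an envelope, and leaves before they choose their inputs. In \cite{ikmop}, the envelopes are exponentially large. We show that they can be small. Together with Theorem \ref{monotone}, this separates OT exponentially from general correlated randomness.

\begin{thm}\label{dealer}
Let $f$ have a circuit of size $s$, counting inputs and fan-in-two gates. Say Alice's input has $n \geq 1$ bits and the output has $t$ bits. Then $f$ has a perfectly secure protocol with one call to a dealer, in which the envelopes and messages total $O(s(n+t))$ bits. The dealer and both parties run in polynomial time, except that Bob must once search for an $\hat x$ with a given value of $f(\hat x,y)$.
\end{thm}

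\noindent The search is trivial for the gap function, though it may be hard in general. The circuit is evaluated as in the TinyTable protocol \cite{tinytable}. The new step is the treatment of forgeries: Bob responds to a detected forgery in a way that exactly cancels the effect of an undetected one.

\begin{proof}
All sums are modulo $2$. To \emph{tag} a string $\sigma$ held by one party, the dealer draws a fresh $h$ from a pairwise independent family, gives $h(\sigma)$ to that party, and gives $h$ to the other. (A random affine map with Toeplitz linear part will do; its description is linear in the lengths of $\sigma$ and $h(\sigma)$.) When the holder later presents a pair $(\sigma',\theta)$, its \emph{discrepancy} is $\theta+h(\sigma')$. We call the presentation a \emph{lie} if $\sigma' \neq \sigma$. Alice's tags have $n$ bits and Bob's have $n+t$.

We may assume that the outputs are carried by distinct gates. The dealer picks a random mask $r_w$ for each wire $w$, and gives the masks of the input wires to their owners. For each gate $g$, with inputs $u,v$ and output $w$, and each $(i,j) \in \{0,1\}^2$, he splits the bit
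\be
g(i+r_u,\, j+r_v) + r_w
\ee
into two random shares, one for each party, and tags both. He also splits the string of output masks into random shares $\sigma_A$ and $\sigma_B$, one for each party, and tags $\sigma_A$.

The parties announce their masked inputs. At each gate in turn, they present the tagged shares indexed by the masked values of its inputs, and add them to get the masked value of its output. Nobody ever aborts, and missing or malformed messages are read as zeros. Let $\Delta_A$ be the sum of the discrepancies Alice observes. Her last message is
\be
(\sigma_A, \text{its tag}) + \Delta_A .
\ee
Bob treats this as a presentation of $\sigma_A$ and uses it, with $\sigma_B$, to unmask a value $z$. Let $\Delta_B$ be the sum of all the discrepancies he observes. He finds the first $\hat x$ with $f(\hat x,y)=z$, taking $\hat x = 0$ if there is none. If $\Delta_B=0$, he sets $x' := \hat x$. Otherwise he draws $x'$ uniformly from $\{0,1\}^n \setminus \{\hat x\}$. He outputs $f(x',y)$. Correctness and the size bound are clear.

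Two observations apply to either cheater. First, up to Alice's last message, the cheater's view is independent of the honest input. Indeed, the honest masked input is uniform. Each honest share is padded by a mask $r_w$ that is independent of the cheater's envelope and of all earlier messages, and its tag is determined by a function the cheater holds. So the simulator can generate this much of the view using a dummy input. The view determines the cheater's effective input (the announced one, unmasked) and which presentations were lies.

Second, suppose the cheater lies. Condition on the inputs, the cheater's coins and envelope, and all the dealer's choices except the functions $h$ held by the honest party. This fixes every message the honest party receives, since those functions are used only at the very end. By pairwise independence, the discrepancy of a lie is still uniform, and it is independent of the other discrepancies. So the honest party's sum $\Delta$ is uniform. If the cheater never lies, then $\Delta$ is the sum of the alterations made to the tags, which the view determines, and all the masked wire values are correct.

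Now let Bob be the cheater, with effective input $y$. If he lies, Alice's last message is uniform. If he doesn't, it can be computed from his view and $f(x,y)$, because $\sigma_A$ is the sum of the masked output, $f(x,y)$, and $\sigma_B$. Either way, the simulator can produce it.

Finally, let Alice be the cheater, with effective input $x$. If she lies, then $\Delta_B$ is uniform given her view and $\hat x$. So $x'=\hat x$ with probability exactly $2^{-n}$, which makes $x'$ uniform on $\{0,1\}^n$. The simulator submits a uniform input. If she doesn't lie, then $f(\hat x,y)=f(x,y)$. When $\Delta_B=0$, the simulator submits $x$. Otherwise it submits a uniform element of $\{0,1\}^n \setminus\{x\}$. This gives the right distribution for every $y$, since deleting $x$ or $\hat x$ removes the same value from the list of values of $f(\cdot,y)$.
\end{proof}

\begin{cor}
For $n \geq 3$, there is a polynomial-time dealer with envelopes of $O(n^2)$ bits such that every perfectly secure protocol implementing it from string OT makes at least $2^n/3-2$ calls on some honest run.
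\end{cor}
\begin{proof}
Take the dealer that Theorem \ref{dealer} provides for $\Gap_{2^n}$. By Theorem \ref{monotone}, its condition number is at least $\kappa(\Gap_{2^n})$. Apply Theorem \ref{monotone} again, this time to the protocol implementing the dealer.
\end{proof}

\appendix

\section{Proof of the encoding lemma}\label{codeapp}

We use the Gilbert--Varshamov argument.

\begin{proof}
Choose an $\ell \times m$ matrix $L$ over $\F_2$ at random. Each nontrivial combination of its rows is uniform in $\F_2^m$. The binary entropy of $1/8$ is less than $3/4$, so at most $2^{3m/4}$ vectors have weight at most $m/8$. Since $\ell, d \leq m/8$, the probability that some nontrivial combination has weight at most $d$ is at most $2^{m/8}\,2^{-m/4} < 1$.

Fix an $L$ for which this doesn't happen. Its rows, together with any $d$ coordinate functionals, are linearly independent. So for uniform $c$, the vector $Lc$ and any $d$ coordinates of $c$ are jointly uniform. Let $\eta$ be $L$ followed by any surjection $\F_2^\ell \to Y$.
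\end{proof}

\section{Nearly perfect protocols}\label{errorapp}

With a positive error, the script lemma is too wasteful, because each of the many transcripts contributes an error of its own. We use cheaters who account for all transcripts at once.

\begin{thm}\label{nearly}
A protocol for $\Gap_M$ with error $\varepsilon \leq 3^{-M}$, whose transcripts contain at most $N$ calls to string OT and no other calls, has $N \geq M/3 - O(\log M)$.
\end{thm}
\begin{proof}
Keep the notation of Section \ref{products}, but build $G_\tau$ from the generalized inverses of Lemma \ref{ot}. Put $E_\tau := A_\tau P_\tau$ and $E'_\tau := P_\tau B_\tau$. Let $\alpha_\tau(b)$ be the $\ell_1$-norm of column $b$ of $E_\tau$, and let $\alpha'_\tau(a)$ be that of row $a$ of $E'_\tau$. For families of numbers indexed like these, write
\be
\langle \alpha, \alpha' \rangle := \sum_{\tau,b,a} \alpha_\tau(b)\, |G_\tau(b,a)|\, \alpha'_\tau(a).
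\ee
Set $S := M^2 3^N$. The proof of the tampering lemma, with $3$ in place of $\kappa(F_i)$, gives $\langle \alpha,\alpha'\rangle \leq S$.

Choose each column of a matrix $U_\tau \geq 0$ to minimize the $\ell_1$-norm $\gamma_\tau(b)$ of column $b$ of $E_\tau - FU_\tau$. The zero vector is a candidate, so column $b$ of $FU_\tau$ has norm at most $2\alpha_\tau(b)$. Choose $V_\tau \geq 0$ in the same way, row by row, and let $\gamma'_\tau(a)$ be the norm of row $a$ of $E'_\tau - V_\tau F$. We claim that
\be\label{errors}
\langle \gamma, \alpha' \rangle \leq 2\varepsilon S \qquad \text{and} \qquad \langle \alpha, \gamma' \rangle \leq 2\varepsilon S.
\ee

Fix $y$. A cheating Bob runs the honest program on $y$, but puts an adapter between it and each call. Let $F_0$ be the matrix of that OT, with the sender indexing rows, and let $H_0$ be as in Lemma \ref{ot}.
\begin{itemize}
\item If Bob is sending, the adapter replaces the program's pair of strings by one drawn from the corresponding row of $\frac13 F_0|H_0|$.
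\item If Bob is receiving, the adapter makes a uniform choice $c$ and receives $s$. It draws a pair of strings from row $(c,s)$ of $\frac23|H_0|$ and answers the program's own choice from that pair.
\end{itemize}
These rows sum to at most one, and Bob quits with the remaining probability. He reports $(\tau,b)$, where $b$ is his real record, if the program ends with an output in $Z_y$. When Alice has input $x$, this report has probability $E_\tau(x,b)\,\omega_\tau(b)$, where
\be
\omega_\tau(b) = 3^{-N_\tau} \sum_z \big(|G_\tau|E'_\tau\big)\big(b,(y,z)\big)
\ee
and $N_\tau \leq N$ is the number of calls in $\tau$.

As in the script lemma, the simulator makes the same report with probability $(Fu_{\tau,b})(x)$ for some vector $u_{\tau,b} \geq 0$. For each $x$, the absolute differences between these probabilities add up to at most $2\varepsilon$. Sum over $x$. By the minimality of $\gamma_\tau(b)$, we get $\sum_{\tau,b} \gamma_\tau(b)\,\omega_\tau(b) \leq 2\varepsilon M$. Summing over $y$ gives the first half of \eqref{errors}. For the second half, Alice uses the same adapters, and we compare the joint distributions of her report and Bob's output.

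Now put $H := \sum_\tau U_\tau G_\tau V_\tau$. Every row and column of $F$ contains a $1$, so the entries in column $b$ of $U_\tau$ are at most $2\alpha_\tau(b)$, and those in row $a$ of $V_\tau$ are at most $2\alpha'_\tau(a)$. The sum therefore converges, and the entries of $H$ are at most $4S$ in absolute value. Correctness gives $\|F - \sum_\tau E_\tau G_\tau E'_\tau\|_1 \leq 2\varepsilon M^2$. Also,
\be
E_\tau G_\tau E'_\tau - FU_\tau G_\tau V_\tau F = (E_\tau - FU_\tau) G_\tau E'_\tau + FU_\tau G_\tau (E'_\tau - V_\tau F).
\ee
It follows that
\be
\|F - FHF\|_1 \leq 2\varepsilon M^2 + \langle\gamma,\alpha'\rangle + 2\langle\alpha,\gamma'\rangle \leq 8\varepsilon S.
\ee

Take $\lambda = \lambda_{M-2}$ and $\xi=\xi_1$ in \eqref{test}, and let $\chi = |u_{M-2}|$, as in Corollary \ref{gap}. The entries of $\lambda$ and $\xi$ are at most $\chi$ in absolute value. (For the extra coordinate of $\lambda$, this holds because the $u_i$ alternate in sign and do not decrease in size.) Hence
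\be
\chi = |\lambda F \xi| \leq |(\lambda F)H(F\xi)| + |\lambda(F-FHF)\xi| \leq 8S + 8\varepsilon S\chi^2 .
\ee
Since $\chi^2 \leq \rho^{2M} \leq 3^M$, we conclude that $\rho^{M-4} \leq \chi \leq 16M^2 3^N$.
\end{proof}

\begin{cor}
For large $k$, there is a function of two $\lceil \log k \rceil$-bit inputs for which every protocol with error $2^{-k}$ needs $\Omega(k)$ string OTs.
\end{cor}
\begin{proof}
Apply Theorem \ref{nearly} with $M$ the largest power of two not exceeding $k/2$. Padding the inputs with ignored bits changes nothing, since a protocol for the padded function is also one for $\Gap_M$.
\end{proof}

\end{document}
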